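\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\Lag}{\mathscr L}
\newcommand{\D}{\mathtt D}
\newcommand{\Id}{{\rm Id}}
\newcommand{\lo}{{\rm low}}
\newcommand{\jap}[1]{\langle #1\rangle}

\title{\bf KAM theory for \\ quasi-linear hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

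\begin{document}
\maketitle

\noindent
{\bf Abstract:} We prove a KAM theorem for translation invariant Lagrangian systems in one space dimension which are hyperbolic with characteristics of constant multiplicity. Under non-resonance conditions on the linear dispersion relation alone, for almost every spatial period there are Cantor families of small, smooth, reducible, quasi-periodic solutions with any number of frequencies.
\\[1mm]
{\sc 2020 AMS subject classification}: 37K55, 35L72, 35B15.

\section{Introduction}

KAM theory for PDEs began with semilinear wave and Schr\"odinger equations in one space dimension, in the works of Kuksin \cite{Ku}, Wayne \cite{Wa}, Craig-Wayne \cite{CW}, Bourgain \cite{Bo} and P\"oschel \cite{Po}. The equations of continuum mechanics and of field theory usually have derivatives in the nonlinearity. For wave equations this is a serious obstacle, because the frequencies grow only linearly. Berti-Biasco-Procesi overcame it for the nonlocal Hamiltonian equation
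$$
y_{tt}-y_{xx}+my+f(Dy)=0\,,\qquad D=\sqrt{-\pa_{xx}+m}\,,
$$
in \cite{BBP1}, and for reversible nonlinearities $g(x,y,y_x,y_t)$ in \cite{BBP2}. Both contain one derivative. A general \emph{local} Lagrangian produces two, and the equation becomes quasi-linear.

For dispersive equations a quasi-linear theory is now available, see Iooss-Plotnikov-Toland \cite{IPT}, Baldi-Berti-Montalto \cite{BBM} and Baldi-Berti-Haus-Montalto \cite{BBHM}. The hyperbolic results are more recent. Feola-Giuliani-Procesi \cite{FGP} treated the Degasperis-Procesi equation. Berti-Feola-Procesi-Terracina \cite{BFPT} reduced linear Klein-Gordon equations with perturbations of order two to constant coefficients, and Chatzikaleas-Smulevici \cite{CS} constructed quasi-periodic null coordinates for them. Xue \cite{Xue} obtained quasi-periodic standing waves of scalar reversible quasi-linear Klein-Gordon equations, under a twist condition. Franzoi-Roulley \cite{FR} found quasi-periodic traveling electron layers.

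The hyperbolic equations in these works have at most two characteristic families, both simple. Physical systems often have more: a plasma carries sound and light, and a sigma model has multiple characteristics. With three or more families, no change of the variables $(t,x)$ straightens all of them in general. With multiple characteristics, the high frequency limit is a non-commutative transport equation.

\smallskip

In this paper we treat the general Euler-Lagrange system
\begin{equation}\label{EL}
\pa_t\Lag_{u_t}+\pa_x\Lag_{u_x}-\Lag_u=0\,,\qquad u(t,x)\in\R^N\,,
\end{equation}
where $\Lag(u,u_t,u_x)$ is a real $C^\infty$ function near $0\in\R^{3N}$. The principal part of \eqref{EL} is ${\sf a}u_{tt}+{\sf b}u_{tx}+{\sf c}u_{xx}$, with ${\sf a}:=\Lag_{u_tu_t}$, ${\sf b}:=\Lag_{u_tu_x}+\Lag_{u_xu_t}$, ${\sf c}:=\Lag_{u_xu_x}$. We assume:

\begin{description}
\item[(H1)] {\sc Hyperbolicity.} Near the origin ${\sf a}$ is invertible, and
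$$
A:=\begin{pmatrix}0&-\Id\\ {\sf a}^{-1}{\sf c}&{\sf a}^{-1}{\sf b}\end{pmatrix}
$$
is diagonalizable, with real eigenvalues of constant multiplicities.
\item[(H2)] {\sc Equilibrium.} $\Lag_u(0)=0$, and $\Lag_u\cdot v\equiv0$ for all $v\in{\cal N}:=\ker\Lag_{uu}(0)$.
\end{description}

If $A(0)$ has simple real eigenvalues and $\Lag_{uu}(0)$ is invertible, these hypotheses put no restriction on the nonlinear terms. The second part of (H2) allows massless fields that enter only through their derivatives.

The equation linearized at $u=0$ acts on $ve^{\ii(\om t+\zeta x)}$ as a Hermitian matrix ${\cal P}(\om,\zeta)$. We fix $\nu\geq1$, a vector $k\in\Z^\nu\setminus\{0\}$ of \emph{tangential sites}, an open interval ${\cal I}\subset(0,\infty)$, and real analytic functions $\bar\om_i:{\cal I}\to\R$ such that $\bar\om_i(\ka)$ is a simple root of $\det{\cal P}(\cdot,\ka k_i)$. Let $v_i(\ka)$ be a corresponding unit null vector, analytic in $\ka$. The linearized equation has the solutions
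$$
U_\xi(\bar\om(\ka)t+\ka kx)\,,\qquad U_\xi(\theta):=\sum_{i=1}^\nu\xi_i\,{\rm Re}\big(v_ie^{\ii\theta_i}\big)\,,\qquad \xi\in\R_+^\nu:=(0,\infty)^\nu\,,
$$
of spatial period $2\pi/\ka$. Our non-resonance conditions concern only the dispersion relation:

\begin{description}
\item[(N1)] The functions $1,\ka,\bar\om_1,\dots,\bar\om_\nu$ are linearly independent on ${\cal I}$.
\item[(N2)] For $\ell\in\Z^\nu\setminus\{0,\pm e_1,\dots,\pm e_\nu\}$, the function $\det{\cal P}(\bar\om(\ka)\cdot\ell,\ka\,k\cdot\ell)$ is not identically zero.
\end{description}

\begin{theorem}\label{main}
Assume {\rm (H1), (H2), (N1), (N2)}. For almost every $\ka\in{\cal I}$ there is a set ${\cal C}_\ka\subset\R^\nu_+$, of density one in $\R_+^\nu$ at the origin, such that for each $\xi\in{\cal C}_\ka$ the system \eqref{EL} has a solution
$$
u(t,x)=U(\om t+\ka kx)\,,\qquad U\in C^\infty(\T^\nu,\R^N)\,,
$$
with $\om\in\R^\nu$ Diophantine and
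\begin{equation}\label{close}
\|U-U_\xi\|_{C^2}\leq|\xi|^{4/3}\,,\qquad|\om-\bar\om(\ka)|\leq|\xi|^{1/3}\,.
\end{equation}
\end{theorem}

No reversibility, parity or twist condition is required. The equation linearized at these solutions is reducible to constant coefficients, see Remark \ref{red}. They are multi-phase wavetrains in the sense of Ablowitz-Benney \cite{AB}, with commensurate wave numbers. The basic example is the following.

\begin{corollary}\label{KG}
Let $c_1,\dots,c_N>0$ be distinct, let $m_1,\dots,m_N>0$, and let
\begin{equation}\label{LKG}
\Lag=\frac12\sum_{a=1}^N\big((\pa_tu_a)^2-c_a^2(\pa_xu_a)^2-m_au_a^2\big)+F(u,u_t,u_x)\,,
\end{equation}
where $F$ is any smooth function vanishing to order three at the origin. Choose any finite number of modes $(a_i,k_i)$, $k_i\neq0$, such that the numbers $m_{a_i}/(c_{a_i}k_i)^2$ are distinct. Then the conclusion of Theorem \ref{main} holds for almost every $\ka>0$, with $\bar\om_i=(c_{a_i}^2\ka^2k_i^2+m_{a_i})^{1/2}$.
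\end{corollary}

In section \ref{sec:app} we deduce the existence of shock-free quasi-periodic solutions of the Euler-Maxwell system. We also treat sigma models with a potential, and wave maps into surfaces of revolution.

Some dispersion, here (N1), is needed: the massless nonlinear string forms singularities, see \cite{KM}. For scalar equations, \cite{BBP1} and \cite{Xue} give information that Theorem \ref{main} does not, since they allow a prescribed period and mass, and the tori of \cite{BBP1} are analytic and elliptic. We make no claim on stability. Our hypotheses even allow $u=0$ to be unstable.

\smallskip

The proof rests on three ideas.

\begin{enumerate}
\item \emph{A Nash-Moser theorem without tame estimates for the inverse.} Quasi-linear KAM proofs usually estimate every transformation in all Sobolev norms, linearly in the high norm of the approximate solution. We only ask that the inverse be \emph{local}: it sends frequencies $\leq\La$ to frequencies $\leq C\La$, up to a tail of one fixed regularity. This may cost arbitrarily many derivatives of the approximate solution. The iteration gains one power of $\La$ per step, while $\La$ grows very slowly. Galerkin schemes go back to \cite{CW}, \cite{Bo} in this context, and locality is a weak form of the off-diagonal decay used there.

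\item \emph{One change of variables for each characteristic family.} We decouple the families up to a smoothing remainder, as in Taylor \cite{Ta}. Then we straighten each one by its own diffeomorphism, as done for two families in \cite{BFPT}, and reduce its matrix transport equation. A KAM iteration removes the remainder. Regularizing first, and then using Melnikov conditions which lose derivatives, follows \cite{BBM}, \cite{BBHM}. By the first point, crude estimates suffice throughout.

\item \emph{Non-selfadjoint normal forms.} We do not preserve the symplectic structure, and we do not separate tangential from normal directions. All low modes form a single block, which may contain Jordan blocks. The Melnikov conditions are imposed on determinants, as in You \cite{You}, and verified by degenerate KAM theory \cite{Ru}, \cite{BaBM}. As in \cite{BBP1}, conservation of momentum limits the resonances. The variational structure serves mainly to show that finitely many counterterms, in the sense of Moser \cite{Mo2}, vanish.
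\end{enumerate}

The paper is organized as follows:
\begin{itemize}
\item {\sc Section \ref{sec:fun}} contains the norms and an elementary symbolic calculus.
\item In {\sc sections \ref{sec:loc}} and {\sc\ref{sec:NM}} we define local operators and prove the abstract Theorem \ref{NM}.
\item In {\sc section \ref{sec:unp}} we prove the transversality of the unperturbed small divisors.
\item In {\sc section \ref{sec:inv}} we reduce and invert the linearized operator.
\item {\sc Section \ref{sec:meas}} contains the measure estimates and the proof of Theorem \ref{main}.
\item {\sc Section \ref{sec:app}} gives the applications. Two KAM lemmata are proved in the Appendix.
\end{itemize}

\section{Functional setting}\label{sec:fun}

Replacing $\ka$ by an integer multiple, we may assume that the entries of $k$ are coprime. After a change of angles in $GL_\nu(\Z)$ we then have $k=e_\nu$. We write
$$
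\theta=(\psi,y)\in\T^{\nu-1}\times\T\,,\qquad\ell=(\ell',\ell_\nu)\,,\qquad\om=(\om',\om_\nu)\,,
$$
so that $\pa_t$ becomes $\pa_\om:=\om\cdot\pa_\theta$ and $\pa_x$ becomes $\ka\pa_y$. Condition (N1) is unchanged. We denote by ${\cal S}$ the set of harmonics $\{0,\pm e_1,\dots,\pm e_\nu\}$, written in the new basis.

\subsection{Norms}

A compact interval $I\subset{\cal I}$ and an integer $p\geq1$ will be fixed in section \ref{sec:unp}. All objects depend on $\ka\in I$, and all operators act for each $\ka$ separately. For a matrix valued $g\in C^p(I)$ we use the algebra norm $|g|_I:=\sum_{q\leq p}\sup|\pa_\ka^qg|/q!$. For $f=\sum f_\ell(\ka)e^{\ii\ell\cdot\theta}$ we set
$$
\|f\|_s:=\sum_\ell\jap\ell^s|f_\ell|_I\,,\qquad[f]_s:=\max_{q\leq p,\ q+|\alpha|\leq s}\sup|\pa_\ka^q\pa_\theta^\alpha f|\,,\qquad\jap\ell:=1+|\ell|\,.
$$
Then
\begin{equation}\label{equiv}
[f]_s\leq C\|f\|_s\leq C_s[f]_{s+p+\nu+1}\,.
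\end{equation}
We denote by $\Pi_\La$ the projection on $|\ell|\leq\La$, and $\Pi_\La^\perp:=\Id-\Pi_\La$.

For a real function $\beta$ let $g_\beta(\psi,y):=(\psi,y+\beta(\theta))$ and ${\cal C}_\beta h:=h\circ g_\beta$. We use the classical consequences of the chain rule and interpolation (see e.g. \cite{Ha}, Part II). For $s\geq s_*:=p+1$,
\begin{equation}\label{tame}
\begin{gathered}
{[fh]_s}\leq C_s([f]_s[h]_{s_*}+[f]_{s_*}[h]_s)\,,\qquad[\phi(f)]_s\leq C_s(1+[f]_s)\,,\\
[f\circ g_\beta^{\pm1}]_s\leq C_s([f]_s+[\beta]_s[f]_{s_*})\,.
\end{gathered}
\end{equation}
In the second bound $\phi$ is smooth and $[f]_{s_*}$ is bounded. In the third, $[\beta]_{s_*}\leq1/2$.

\subsection{The nonlinear equation}

Let $\xi$ vary in a compact set $\Xi\subset\R_+^\nu$. All constants will be uniform on $\Xi$. We look for solutions $\e U$ with $U$ close to $U_\xi$. Let $E(U,\om)$ be the left hand side of \eqref{EL}, written on $\T^\nu$. The unknown is $z=(U,\om,\lambda)$, with counterterms $\lambda=(\lambda_0,\dots,\lambda_\nu)\in{\cal N}\times\R^\nu$, and $\|z\|_s:=\|U\|_s+|\om|_I+|\lambda|_I$. We set
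\begin{equation}\label{F}
{\cal F}(z):=\e^{-1}E(\e U,\om)+\lambda_0+\sum_{i=1}^\nu\lambda_i\pa_{\theta_i}U_\xi\,,\qquad z_0:=(U_\xi,\bar\om,0)\,.
\end{equation}

\begin{lemma}\label{noether}
If, for some $\ka$, ${\cal F}(z)=0$ and $U$ is close enough to $U_\xi$ in $C^1$, then $\lambda=0$.
\end{lemma}

\begin{proof}
The action $\int_{\T^\nu}\Lag\,d\theta$ is invariant under translations of $\theta$, so $\int E\cdot\pa_{\theta_j}U=0$. Hence $\sum_{i\geq1}\lambda_i\int\pa_{\theta_i}U_\xi\cdot\pa_{\theta_j}U=0$ for all $j$. This matrix is close to an invertible Gram matrix, and so $\lambda_1=\dots=\lambda_\nu=0$. By (H2), $\int E\cdot\lambda_0=0$, which gives $\lambda_0=0$.
\end{proof}

\subsection{Symbolic calculus}

Let $\g\in(0,1)$ be the constant in the Melnikov conditions. We shall work under the assumption
\begin{equation}\label{adm}
\|z-z_0\|_{s_0}\leq2\,,\qquad\g\leq1/C\,,\qquad\e\leq\g^{2C}\,.
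\end{equation}

\begin{definition}{\bf (Small quantities)}
A number, constructed from $(z,\e,\g)$, is \emph{small} if there are $s_0$ and $C$ such that it is defined, and bounded by $\e\g^{-C}\leq\e^{1/2}$, whenever \eqref{adm} holds. A function $f$ is small if $\|f\|_s$ is small for every $s$, with $s_0$ and $C$ depending on $s$.
\end{definition}

Only finitely many such bounds are used in the end, so one choice of $s_0$ and $C$ serves for all of them. Their size plays no role. By \eqref{equiv} and \eqref{tame}, small functions are stable under products, derivatives, smooth maps vanishing at zero, and composition with $g_\beta^{\pm1}$ for small $\beta$. Moreover $g_\beta^{-1}=g_{\tilde\beta}$ with $\tilde\beta$ small.

A matrix symbol $P(\theta,j)=\sum_\ell P_\ell(j)e^{\ii\ell\cdot\theta}$, $j\in\Z$, defines the operator $ve^{\ii\ell\cdot\theta}\mapsto P(\theta,\ell_\nu)ve^{\ii\ell\cdot\theta}$. Set
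$$
|P|_{r,s}:=\sum_\ell\jap\ell^s\sup_j\jap j^{-r}|P_\ell(j)|_I\,.
$$
The product has coefficients $(PQ)_\ell(j)=\sum_nP_{\ell-n}(j+n_\nu)Q_n(j)$. Therefore
\begin{equation}\label{prod}
|PQ|_{r+r',s}\leq|P|_{r,s}\,|Q|_{r',s+|r|}\,.
\end{equation}
Let $\pi_0$ be the average in $y$, and let $\D:=\pa_y+\pi_0$, which is invertible.

\begin{definition}
For $r\in\Z$, we write $P\in\Psi^r$ if, for every $M$,
$$
P=\sum_{-M<i\leq r}p_i(\theta)\D^i+R\,,
$$
where the $p_i$ are small and $|R|_{-M,s}$ is small for all $s$. We call $p_r$ the leading coefficient. A \emph{classical multiplier} of order $r$ is a symbol independent of $\theta,z,\e,\g$, analytic in $\ka$, which for large $|j|$ is a convergent series in the powers $(\ii j)^i$, $i\leq r$.
\end{definition}

\begin{lemma}\label{calc}
{\rm (i)} $\Psi^r\Psi^{r'}\subset\Psi^{r+r'}$, and the leading coefficients multiply. The same holds if one factor is a classical multiplier. Moreover $[\pa_\om,\Psi^r]\subset\Psi^r$.

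{\rm (ii)} If $Q\in\Psi^0$, then $(\Id+Q)^{-1}\in\Id+\Psi^0$.
\end{lemma}

\begin{proof}
Let $d(j)$ be the symbol of $\D$. Then
$$
\Big|d(j+n)^r-\sum_{i<M}\binom ri(\ii n)^id(j)^{r-i}\Big|\leq C\jap n^C\jap j^{r-M}\,.
$$
This is Taylor's formula for $|j|>2|n|$, and is trivial otherwise. It gives the expansion of $\D^r$ composed with a multiplication, and (i) follows by \eqref{prod}.

For (ii), write $\Id+Q=(\Id+q_0)(\Id-Q')$ with $Q'\in\Psi^{-1}$. The Neumann series of $Q'$ converges in $|\ |_{0,s}$, and $(\Id-Q')^{-1}=\sum_{i<M}Q'^i+Q'^M(\Id-Q')^{-1}$.
\end{proof}

\begin{lemma}\label{egorov}{\bf (Changes of variables)}
Let $\beta,\beta'$ be small real functions.

{\rm (i)} ${\cal C}_\beta^{-1}\D^r{\cal C}_\beta-\D^r\in\Psi^r$ for all $r\in\Z$.

{\rm (ii)} Let $R^0$ be a classical multiplier of order $-M$, and let $R\in\Psi^{-M}$. If $M\geq2s+p+\nu+4$, then $|{\cal C}_\beta^{-1}(R^0+R){\cal C}_{\beta'}-R^0|_{-s,s}$ is small.
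\end{lemma}

\begin{proof}
(i) We have ${\cal C}_\beta^{-1}\D{\cal C}_\beta h=\D h+(\beta_y\circ g_\beta^{-1})\pa_yh+\pi_0(\tilde\beta_yh)$. This operator is $(\Id+Q)\D$ with $Q\in\Psi^0$, and Lemma \ref{calc} applies to its powers.

(ii) For each $\psi$, the operators $R^0$ and $R$ are integral operators in $y$. Their kernels $K^0(y-y')$ and $K(\psi,y,y')$ are respectively bounded and small in $[\ ]_{M-2}$. The transformed operator has kernel
$$
(K^0+K)\big(\psi,\,y+\tilde\beta(\psi,y),\,y'+\tilde\beta'(\psi,y')\big)\,\big(1+\tilde\beta'_y(\psi,y')\big)\,.
$$
Its difference with $K^0$ is small in $[\ ]_{M-3}$. The coefficient of index $(\ell,j)$ of a symbol is the Fourier coefficient of index $(\ell',\ell_\nu+j,-j)$ of the kernel. For the difference, its norm $|\ |_I$ is thus at most a small number times $(\jap\ell+|j|)^{-(M-3-p)}$.
\end{proof}

\section{Local operators}\label{sec:loc}

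For $\La\geq1$ we set
$$
\|f\|_{\La,s}:=\|\Pi_\La f\|_0+\|\Pi_\La^\perp f\|_s\,.
$$
This norm decreases as $\La$ grows. Components which do not depend on $\theta$, such as $\om$ and $\lambda$, are treated as having frequency zero. Fix an integer $\sigma$.

\begin{definition}{\bf (Local operator)}
A linear operator $O$ is \emph{local with loss $m$} if
$$
\|Of\|_{C\La,s-m}\leq C(\La/\g)^m\|f\|_{\La,s}\qquad\forall\,\La\geq1\,,\quad m\leq s\leq\sigma\,,
$$
with $C$ independent of $z,\e,\g$.
\end{definition}

Sums and products of local operators are local, and in a product the losses add up. The point of the next lemma is that the losses do not depend on $\sigma$.

\begin{lemma}\label{local}
The following operators are local.
\begin{enumerate}
\item An operator with $|P|_{0,\sigma}\leq C$, or with $\|Of\|_\sigma\leq C\|f\|_0$. The loss is $0$.
\item ${\cal C}_\beta$, if $\|\beta\|_{\sigma+\nu+2}\leq1/2$. The loss is $p+\nu$.
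\item An operator whose matrix in the Fourier basis has a bounded band, and entries of norm at most $C(\jap\ell/\g)^\mu$. The loss is $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to prove, for unit vectors $v$, that
\begin{equation}\label{crit}
\|O(ve^{\ii\ell\cdot\theta})\|_{2\jap\ell,\sigma}\leq C(\jap\ell/\g)^m\,.
\end{equation}
Indeed, \eqref{crit} bounds $\|O(ve^{\ii\ell\cdot\theta})\|_{4\La,s-m}$ by $C(\La/\g)^m$ if $|\ell|\leq\La$, and by $C\g^{-m}\jap\ell^s$ for all $\ell$. Summing over the Fourier series of $f$ gives the claim.

If $|\ell+n|>2\jap\ell$, then $|n|\geq|\ell+n|/2\geq|\ell|$. This gives \eqref{crit} in case 1, and case 3 is immediate. In case 2, the coefficient of index $\ell+n$ is the mean of $e^{\ii(\ell_\nu\beta-n\cdot\theta)}$. Its norm is always at most $C\jap\ell^p$. For $|n|\geq|\ell|$ the gradient of the phase has modulus at least $|n|/2$, and integration by parts gives the bound $C\jap\ell^p\jap n^{-\sigma-\nu-1}$.
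\end{proof}

\section{An abstract Nash-Moser theorem}\label{sec:NM}

In this section ${\cal F}$ is any map acting for each $\ka$ separately, and $z_0$ is a trigonometric polynomial of degree at most $C_0$, with $\|z_0\|_0\leq C_0$. We assume that there are integers $s_0\geq m$ and constants $C_s\geq1$ such that the following holds for all smooth $z$ with $\|z-z_0\|_{s_0}\leq\e^{1/2}$.

\begin{description}
\item[(F1)] $\|{\cal F}(z_0)\|_0\leq C_0\e$, and $\|{\cal F}(z)\|_s\leq C_s(1+\|z\|_{s+m})$ for all $s$.
\item[(F2)] $\|{\cal F}'(z)h\|_0\leq C_0\|h\|_m$. If $\|h\|_m\leq1$, the remainder ${\cal Q}(z,h):={\cal F}(z+h)-{\cal F}(z)-{\cal F}'(z)h$ satisfies $\|{\cal Q}(z,h)\|_0\leq C_0\|h\|_m^2$.
\item[(F3)] {\sc Local inverse.} There are a set ${\cal O}(z)\subset I$ and an operator $G(z)$, defined for all $\ka\in I$, such that for $\La\geq1$ and $f=\Pi_\La f$
$$
\|G(z)f\|_{C_0\La,3m+2}\leq C_0(\La/\g)^m\|f\|_0\,,\qquad{\cal F}'(z)G(z)f=f\quad\text{for }\ka\in{\cal O}(z)\,.
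$$
\end{description}

Note that $s_0$ may be arbitrarily large compared to $m$, and that $G(z)$ is not estimated in the norm $\|\ \|_{s_0}$.

\begin{theorem}\label{NM}
Assume {\rm (F1)-(F3)} and let $S:=4(s_0+2m+1)$. If $\e$ is small enough and $\g\geq\e^{1/(2S)}$, there is a sequence $z_n$ converging to some $z_\infty$ in every norm $\|\ \|_s$, with
\begin{equation}\label{conv}
\|z_n-z_0\|_{s_0}\leq\e^{1/2}\,,\qquad\|z_n-z_\infty\|_{s_0}\leq2^{-n}\,,
\end{equation}
such that ${\cal F}(z_\infty)=0$ for all $\ka\in\bigcap_n{\cal O}(z_n)$.
\end{theorem}

\begin{proof}
{\sc The scales.} Let $z$ be a trigonometric polynomial of degree at most $\La$, with $\|z-z_0\|_{s_0}\leq\e^{1/2}$. For an integer $b\geq S$ put $\La':=\La^{1+1/b}/C_0$. By (F1), $\|\Pi_{\La'}^\perp{\cal F}(z)\|_0\leq C'_s\La^{m-s/b}$ for every $s$. Taking $s=b(2b+m+3)$ we get
\begin{equation}\label{tail}
\|\Pi^\perp_{\La'}{\cal F}(z)\|_0\leq\tfrac13\La^{-2b-2}\qquad\text{if }\La\geq\La^*(b)\,,
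\end{equation}
where $\La^*(b)$ does not depend on $\e$ and may be taken increasing to infinity.

Define $\La_0$ by $\delta_0:=\e^{3/4}=\La_0^{-S-1}$. For small $\e$ we have $\La_0\geq\max\{\La^*(S),\g^{-1},C_0,4\}$. Given $\La_n$, let $b_n\geq S$ be the largest integer with $\La_n\geq\La^*(b_n)$, and set
$$
\La_{n+1}:=\La_n^{1+1/b_n}\,,\qquad\delta_{n+1}:=\delta_n/\La_{n+1}\,.
$$
Both $\La_n$ and $b_n$ are non-decreasing and tend to infinity. Write $\delta_n=\La_n^{-E_n}$. Then $E_0=S+1$ and $E_{n+1}=1+E_nb_n/(b_n+1)$. By induction $E_n\leq E_{n+1}\leq b_n+1$. Since $E_{n+1}-E_n=1-E_n/(b_n+1)$, we have $E_n\to\infty$. In particular
\begin{equation}\label{scales}
\delta_n=\La_{n+1}^{1-E_{n+1}}\leq\La_{n+1}^{-S}\,,\qquad\delta_{n+1}\geq\La_n^{-2b_n-2}\,,\qquad\delta_n\leq4^{-n}\e^{3/4}\,.
\end{equation}

{\sc The iteration.} We construct $z_n$, of degree at most $\La_n$, and a function $f_n$, both defined for all $\ka\in I$, such that
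$$
\|f_n\|_0\leq\delta_n\,,\qquad f_n={\cal F}(z_n)\quad\text{for }\ka\in\bigcap_{i<n}{\cal O}(z_i)\,.
$$
We start with $f_0:={\cal F}(z_0)$. With $\La':=\La_{n+1}/C_0$ we define
$$
H_n:=G(z_n)\Pi_{\La'}f_n\,,\qquad h_n:=-\Pi_{\La_{n+1}}H_n\,,\qquad z_{n+1}:=z_n+h_n\,,
$$
$$
f_{n+1}:=\Pi_{\La'}^\perp{\cal F}(z_n)+{\cal F}'(z_n)\Pi_{\La_{n+1}}^\perp H_n+{\cal Q}(z_n,h_n)\,.
$$
By (F3), $f_{n+1}={\cal F}(z_{n+1})$ on $\bigcap_{i\leq n}{\cal O}(z_i)$. Since $\g^{-1}\leq\La_{n+1}$, (F3) also gives
\begin{equation}\label{hn}
\|h_n\|_s\leq C''_s\La_{n+1}^{s+2m}\delta_n\,,\qquad\|\Pi^\perp_{\La_{n+1}}H_n\|_m\leq C_0\La_{n+1}^{-2}\delta_n\,.
\end{equation}
The first term of $f_{n+1}$ is at most $\delta_{n+1}/3$, by \eqref{tail} and \eqref{scales}. The second is at most $C\La_{n+1}^{-2}\delta_n$. The third is at most $C\La_{n+1}^{6m}\delta_n^2\leq C\La_{n+1}^{-2}\delta_n$. Hence $\|f_{n+1}\|_0\leq\delta_{n+1}$ if $\La_0$ is large.

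By \eqref{scales}, \eqref{hn} and the choice of $S$, we have $\|h_n\|_{s_0}\leq\delta_n^{3/4}\leq2^{-n}\e^{9/16}$. This allows the iteration to continue, and proves \eqref{conv}. Finally $E_n\to\infty$ implies, for each $s$, that $\|h_n\|_s\leq\delta_n^{1/2}$ for large $n$.
\end{proof}

\section{The unperturbed small divisors}\label{sec:unp}

\subsection{First order form}

The derivative of \eqref{F} with respect to $U$ is
$$
L={\sf a}\pa_\om^2+\ka{\sf b}\pa_\om\pa_y+\ka^2{\sf c}\pa_y^2+{\sf d}_0\pa_\om+\ka{\sf d}_1\pa_y+{\sf d}_2\,.
$$
Each coefficient is the sum of a constant matrix, independent of $\ka$ and $\om$, and a small function. With $w=(\ka\D h,\pa_\om h)$, the equation $Lh=f$ is equivalent to ${\cal L}w=(0,{\sf a}^{-1}f)$, where
\begin{equation}\label{first}
{\cal L}:=\pa_\om+\begin{pmatrix}0&-\ka\D\\{\sf a}^{-1}(\ka^2{\sf c}\pa_y^2+\ka{\sf d}_1\pa_y+{\sf d}_2)(\ka\D)^{-1}&{\sf a}^{-1}(\ka{\sf b}\pa_y+{\sf d}_0)\end{pmatrix}.
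\end{equation}
Thus ${\cal L}\in\pa_\om+{\cal A}^0+\Psi^1$, where ${\cal A}^0$ is a classical multiplier. For $j\neq0$, the matrix ${\cal A}^0(j)/(\ii\ka j)$ is a polynomial in $1/(\ii\ka j)$ with constant term $A(0)$.

Let $c_\rho$, $\rho=1,2,\dots$, be the distinct eigenvalues of $A(0)$. We call $\rho$ a \emph{family}. By analytic perturbation theory (\cite{Ka}, Chapter II) there are an integer $j_1$ and a classical multiplier $V$ of order $0$, with classical inverse, such that ${\cal A}:=V^{-1}{\cal A}^0V$ satisfies
\begin{equation}\label{block}
{\cal A}(j)=\bigoplus_\rho\Big(\ii\ka c_\rho j+B_\rho\big(1/(\ii\ka j)\big)\Big)\,,\qquad|j|>j_1\,,
\end{equation}
with $B_\rho$ holomorphic near $0$. For $|j|\leq j_1$ we take $V(j):=V(\infty)$. Here $\ka$ varies in an arbitrary compact interval $I_0\subset{\cal I}$.

\subsection{Blocks}

Let $j_0\geq j_1$. We split the $\C^{2N}$-valued functions of $y$ into \emph{blocks} $J$. The \emph{high} block $J=(j,\rho)$, with $|j|>j_0$, consists of the harmonic $e^{\ii jy}$ in the family $\rho$, and $|J|:=|j|$. The block $J=\lo$ consists of all harmonics $|j|\leq j_0$, and $|J|:=0$.

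We shall conjugate ${\cal L}$ to a normal form
\begin{equation}\label{NF}
{\cal D}=\om'\cdot\pa_\psi+\bigoplus_J{\cal B}_J\,,
\end{equation}
with constant matrices ${\cal B}_J$. On the way we shall meet corrected speeds $\tilde c_\rho\in\R$ and matrices $\tilde B_\rho$. The \emph{divisors} are the following linear maps $T_\iota$, of bounded dimension:
\begin{equation}\label{div}
\begin{array}{lll}
{\rm (a)}&\ii\om\cdot\ell\quad\text{and}\quad\ii(\om\cdot\ell+\tilde c_\rho\ell_\nu)\,,&\ell\neq0\,,\\[1mm]
{\rm (b)}&X\mapsto\ii(\om\cdot\ell+\tilde c_\rho\ell_\nu)X+[\tilde B_\rho,X]\,,&\ell\neq0\,,\\[1mm]
{\rm (c)}&X\mapsto\ii\om'\cdot\ell'X+{\cal B}_JX-X{\cal B}_{J'}\,,&(\ell',J,J')\neq(0,J,J)\,,\\[1mm]
{\rm (d)}&\ii\om'\cdot\ell'+{\cal B}_J\,,&(\ell',J)\neq(0,\lo)\,.
\end{array}
\end{equation}
The weight $\jap\iota$ is $\jap\ell$ in (a) and (b), $\jap{\ell'}+|J|+|J'|$ in (c), and $\jap{\ell'}+|J|$ in (d). We also define a normalizing factor $\Delta_\iota$. If $\iota$ is of type (c), with $J=(j,\rho)$ and $J'=(j',\rho)$ in the same family, then $\Delta_\iota:=\jap{(\ell',j-j')}$. Otherwise $\Delta_\iota:=\jap\iota$.

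The unperturbed divisors $\bar T_\iota$ are those with
$$
\om=\bar\om\,,\qquad\tilde c_\rho=\ka c_\rho\,,\qquad\tilde B_\rho=B_\rho(0)\,,\qquad{\cal B}_{(j,\rho)}=\ii(\bar\om_\nu+\ka c_\rho)j+B_\rho\big(1/(\ii\ka j)\big)\,,
$$
and with a matrix ${\cal B}_\lo=\bar{\cal B}_\lo$, analytic in $\ka$, to be chosen below.

\begin{lemma}\label{limits}
For any choice of $j_0$ and $\bar{\cal B}_\lo$, every sequence of distinct indices has a subsequence along which $\det(\bar T_\iota/\Delta_\iota)$ converges in $C^\infty$ to an analytic function which is not identically zero.
\end{lemma}

\begin{proof}
We consider type (c). The other types are simpler. Let $j,j'$ be the harmonics of $J,J'$, with the value $0$ for the low block, and let $\ell:=(\ell',j-j')$. Then
$$
\bar T_\iota=\ii\big(\bar\om\cdot\ell+\ka(c_\rho j-c_{\rho'}j')\big)\Id+O(1)\,,
$$
where the last term is bounded with all its derivatives. We may assume that the families, and the low or high nature of the two blocks, are fixed.

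Suppose that $\Delta_\iota\to\infty$. A subsequence of $\bar T_\iota/\Delta_\iota$ converges to $\ii(\bar\om\cdot\hat\ell+\ka\hat c)\Id$, with $\hat\ell\in\R^\nu$ and $\hat c\in\R$. If $\hat\ell=0$, the two blocks are high and belong to different families, and $j/\Delta_\iota$, $j'/\Delta_\iota$ have the same nonzero limit. Then $\hat c\neq0$. In all cases the limit is not identically zero, by (N1).

Suppose that $\Delta_\iota$ is bounded. Then the blocks are in the same family, $|j|\to\infty$, and we may assume that $\ell\neq0$ is fixed. The limit is the unperturbed divisor of type (b). Its eigenvalues are $\ii(\bar\om\cdot\ell+\ka c_\rho\ell_\nu)$ plus constants, and none vanishes identically, by (N1).
\end{proof}

\subsection{The low block and transversality}

First apply Lemma \ref{limits} with $j_0=j_1$ and $\bar{\cal B}_\lo=\bigoplus_{|j|\leq j_1}(\ii\bar\om_\nu j+{\cal A}(j))$. Among these \emph{provisional} divisors, only finitely many have identically zero determinant. We fix $j_0\geq j_1$ larger than $|J|$ for all blocks occurring in them.

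Outside a finite subset of $I_0$, the distinct eigenvalues of each ${\cal A}(j)$, $|j|\leq j_0$, and their spectral projections are analytic in $\ka$. On each remaining interval we list them as $\mu_\alpha$, $P_\alpha$, with harmonic $j_\alpha$. Call two functions of $\ka$ equivalent if their difference is $\ii\bar\om'\cdot n$ for some $n\in\Z^{\nu-1}$. Choose one representative in each class, taking $0$ in the class of $0$. Then define $n_\alpha\in\Z^{\nu-1}$ by requiring that
$$
\hat\mu_\alpha:=\ii\bar\om'\cdot n_\alpha+\ii\bar\om_\nu j_\alpha+\mu_\alpha
$$
be the representative of its class. By (N1),
\begin{equation}\label{rot}
\ii\bar\om'\cdot\ell'+\hat\mu_\alpha-\hat\mu_\beta\not\equiv0\,,\qquad\ii\bar\om'\cdot\ell'+\hat\mu_\alpha\not\equiv0\,,\qquad\forall\,\ell'\neq0\,.
\end{equation}
Let ${\cal R}$ be the operator equal to $\sum_\alpha e^{\ii n_\alpha\cdot\psi}P_\alpha$ on the low block, and to the identity on the high ones. Then ${\cal R}^{-1}(\pa_\om+{\cal A}){\cal R}$ has the form \eqref{NF}, with low block
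$$
{\cal B}^0_\lo(\om):=\sum_\alpha\big(\ii\om'\cdot n_\alpha+\ii\om_\nu j_\alpha+{\cal A}(j_\alpha)\big)P_\alpha\,.
$$
We set $\bar{\cal B}_\lo:={\cal B}^0_\lo(\bar\om)$. Its eigenvalues are the $\hat\mu_\alpha$. By (N2), after removing finitely many more values of $\ka$,
\begin{equation}\label{nonres}
{\cal P}(\bar\om\cdot\ell,\ka\ell_\nu)\ \text{ is invertible for all }\ \ell=(n_\alpha,j_\alpha)\notin{\cal S}\,.
\end{equation}
From now on $I\subset I_0$ is any compact interval which avoids the removed points. Countably many such intervals cover ${\cal I}$ up to a countable set.

\begin{lemma}\label{trans}{\bf (Transversality)}
There are an integer $p$ and constants $c_*,C>0$ with the following property. For every $\iota$, and every $T\in C^p(I)$ with $|T-\bar T_\iota|_I\leq c_*\Delta_\iota$,
$$
{\rm meas}\{\ka\in I:\ |\det T(\ka)|<t\}\leq Ct^{1/p}\,,\qquad\forall\,t>0\,.
$$
\end{lemma}

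\begin{proof}
No $\det\bar T_\iota$ vanishes identically. For types (a) and (b) this follows from (N1), and for indices involving only the low block from \eqref{rot}. If $\iota$ involves a high block $J$, split the low block, if present, by the projections $P_\alpha$. This shows that the eigenvalues of $\bar T_\iota$ are among those of finitely many provisional divisors involving $J$. These are invertible for all but finitely many $\ka$, by the choice of $j_0$.

By Lemma \ref{limits}, the closure of the set of functions $\det(\bar T_\iota/\Delta_\iota)$ is compact in $C^\infty(I)$, and consists of nonzero analytic functions. Hence there are $p$ and $c>0$ such that each of them satisfies $\max_{q<p}|f^{(q)}(\ka)|\geq2c$ at every $\ka\in I$. For $c_*$ small, $f:=\det(T/\Delta_\iota)$ satisfies the same bound with $c$, and is uniformly bounded in $C^p$.

We can therefore divide $I$ into a bounded number of intervals, on each of which one derivative of order $q<p$ of ${\rm Re}f$ or ${\rm Im}f$ has modulus at least $c/4$. On such an interval, for small $t$, the set $\{|f|<t\}$ is empty if $q=0$. If $q\geq1$ it has measure at most $Ct^{1/q}$, by the usual sublevel estimate (see \cite{Ru}). Finally $|\det T|\geq|f|$.
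\end{proof}

This fixes $p$. There are $O(R^{\nu+1})$ indices of weight at most $R$, and we set $\tau:=p(\nu+3)$.

\section{Inversion of the linearized operator}\label{sec:inv}

The Melnikov conditions are
\begin{equation}\label{mel}
|\det T_\iota|\geq2\g\jap\iota^{-\tau}\,.
\end{equation}
In order to define all objects for every $\ka\in I$, we replace the inverse of a divisor by
$$
T_\iota^\dagger:=\chi\big(\g^{-2}\jap\iota^{2\tau}|\det T_\iota|^2\big)\,T_\iota^{-1}\,,
$$
where $\chi$ is smooth, $\chi=0$ on $[0,1/2]$ and $\chi=1$ on $[1,\infty)$. If $|T_\iota|_I\leq C\jap\iota$, Cramer's rule gives
\begin{equation}\label{dagger}
|T_\iota^\dagger|_I\leq C(\jap\iota/\g)^\mu\,,
\end{equation}
where the integer $\mu$ depends only on $p$, $\tau$ and the largest dimension of a divisor.

We need two KAM lemmata of classical type, proved in the Appendix. The first is a version of Moser's theorem on vector fields on the torus \cite{Mo1}, see also \cite{FGMP}.

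\begin{lemma}\label{straight}{\bf (Straightening)}
Let $\om$ and $c$ be real and bounded in $C^p(I)$, and let $r$ be a small real function. There are a small real function $\beta$ and a real $\tilde c$, with $\tilde c-c$ small, such that
$$
{\cal C}_\beta^{-1}\big(\pa_\om+(c+r)\pa_y\big){\cal C}_\beta=\pa_\om+\tilde c\,\pa_y
$$
for all $\ka$ at which the numbers $\ii(\om\cdot\ell+\tilde c\ell_\nu)$, $\ell\neq0$, satisfy \eqref{mel}.
\end{lemma}

For the second, consider on a torus $\T^d$ an operator ${\cal D}=\varpi\cdot\pa+\bigoplus_J{\cal B}_J$, with countably many blocks of bounded dimension, $|\varpi|_I\leq C$ and $|{\cal B}_J|_I\leq C(1+|J|)$. A perturbation $R$ is a block matrix depending on the angles. Its Fourier coefficients $R_\iota$ have indices $\iota=(n,J,J')$, $n\in\Z^d$, of weight $\jap\iota:=\jap n+|J|+|J'|$. We set $\|R\|_s:=\sum_\iota\jap\iota^s|R_\iota|_I$.

\begin{lemma}\label{reduce}{\bf (Reducibility)}
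There is $\mu_1$ with the following property. Let $s\geq1$, let $\g$ be small enough depending on $s$, and let $\eta:=\|R\|_{s+\mu_1}\leq\g^{\mu_1}$. Then there are $W$ and ${\cal D}'=\varpi\cdot\pa+\bigoplus{\cal B}'_J$, independent of $s$, with
$$
\|W\|_s+\sup_J|{\cal B}_J'-{\cal B}_J|_I\leq\eta\g^{-\mu_1}\,,
$$
such that $({\cal D}+R)(\Id+W)=(\Id+W){\cal D}'$ for all $\ka$ at which the divisors of type {\rm (c)} of ${\cal D}'$ satisfy \eqref{mel}.
\end{lemma}

\subsection{Reduction to constant coefficients}

\begin{proposition}\label{reduction}
For every $\sigma\geq1$ there are $s_0$ and $C$ such that, under \eqref{adm}, the following holds. There are a normal form \eqref{NF}, speeds $\tilde c_\rho$, matrices $\tilde B_\rho$, and an operator
$$
\Phi=V(\Id+Q_1)\,{\cal C}\,(\Id+Q_2)\,{\cal R}\,(\Id+Q_3)\,,\qquad{\cal C}=\bigoplus_\rho{\cal C}_{\beta_\rho}\,,
$$
all defined for every $\ka\in I$, with these properties.
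\begin{enumerate}
\item The norms $|Q_i|_{0,\sigma}$, $\|\beta_\rho\|_{\sigma+\nu+2}$, $\|\tilde\beta_\rho\|_{\sigma+\nu+2}$ are at most $\e^{1/2}$. So are the norms $|\ |_I$ of
$$
\tilde c_\rho-\ka c_\rho\,,\quad\tilde B_\rho-B_\rho(0)\,,\quad{\cal B}_\lo-{\cal B}_\lo^0(\om)\,,\quad{\cal B}_{(j,\rho)}-\ii(\om_\nu+\tilde c_\rho)j-B_\rho\big(1/(\ii\ka j)\big)\,.
$$
\item ${\cal L}\Phi=\Phi{\cal D}$ on the set ${\cal O}(z)$ of those $\ka$ at which all the divisors \eqref{div} satisfy \eqref{mel}.
\item If $\|z-z_0\|_{s_0}$ and $\|z'-z_0\|_{s_0}$ are at most $\e^{1/2}$, then
\begin{equation}\label{stab}
|T_\iota(z)-\bar T_\iota|_I\leq C\e^{1/2}\Delta_\iota\,,\qquad\sup_I|T_\iota(z)-T_\iota(z')|\leq C\jap\iota\|z-z'\|_{s_0}\,.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $s_1:=\sigma+\mu_1+2$ and $M:=2s_1+p+\nu+4$. We call $R$ a \emph{remainder} if $|R|_{-s_1,s_1}$ is small. Elements of $\Psi^{-M}$ are remainders. By \eqref{prod}, remainders are stable under multiplication on either side by ${\cal R}^{\pm1}$ and by elements of $\Id+\Psi^0$.

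From Step 3 on, the conjugations are exact only where \eqref{mel} holds. In each step the new operator is defined for all $\ka$ by the stated formula, and the next step is applied to it.

\smallskip
{\sc Step 1: the principal symbol.} We have $V^{-1}{\cal L}V=\pa_\om+{\cal A}+P$ with $P\in\Psi^1$. By Lemma \ref{calc}, conjugation by $\Id+Q$ with $Q\in\Psi^0$ preserves this form.

Up to a constant change of basis, the leading coefficient of ${\cal A}+P$ is $\ka A$, evaluated at $\e(U,\pa_\om U,\ka\pa_yU)$. By (H1), the eigenvalues and the spectral projections $\Pi_\rho$ of $A$ are smooth, and $A$ is scalar on the range of each $\Pi_\rho$. Conjugating by $\sum_\rho\Pi_\rho\Pi_\rho(0)$, which differs from the identity by a small function, we obtain the leading coefficient
$$
\Gamma=\bigoplus_\rho\Gamma_\rho\Id\,,\qquad\Gamma_\rho=\ka c_\rho+r_\rho(\theta)\,,
$$
with $r_\rho$ small and real.

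\smallskip
{\sc Step 2: decoupling of the families.} Suppose that the off-diagonal part of $P$ is in $\Psi^r$, $r\leq0$, with leading coefficient $(p_{\rho\rho'})$. Conjugation by $\Id+q\D^{r-1}$ adds to $P$ an element of $\Psi^r$ with leading coefficient $[\Gamma,q]$. The choice $q_{\rho\rho'}:=-p_{\rho\rho'}/(\Gamma_\rho-\Gamma_{\rho'})$, $q_{\rho\rho}:=0$, lowers the order of the off-diagonal part by one. After $M$ such steps the operator is
$$
\bigoplus_\rho\Big(\pa_\om+\Gamma_\rho\pa_y+\sum_{-M<i\leq0}(M_{\rho i}+p_{\rho i})\D^i\Big)+R^0+R\,,
$$
where the $p_{\rho i}$ are small and $R\in\Psi^{-M}$. We have used \eqref{block} to write
$$
{\cal A}=\bigoplus_\rho\Big(\ka c_\rho\pa_y+\sum_{-M<i\leq0}M_{\rho i}\D^i\Big)+R^0\,,\qquad M_{\rho0}=B_\rho(0)\,,
$$
with $R^0$ a classical multiplier of order $-M$. The product of the transformations of Steps 1 and 2 is $\Id+Q_1$.

\smallskip
{\sc Step 3: straightening.} Apply Lemma \ref{straight} to each $\pa_\om+\Gamma_\rho\pa_y$. This gives $\beta_\rho$ and $\tilde c_\rho$. Put $X_\rho:=\pa_\om+\tilde c_\rho\pa_y$. By Lemma \ref{egorov}, conjugation by ${\cal C}$ yields
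\begin{equation}\label{step3}
\bigoplus_\rho\Big(X_\rho+\sum_{-M<i\leq0}M_{\rho i}\D^i+P_\rho\Big)+R^0+R\,,
\end{equation}
where $P_\rho\in\Psi^0$ and $R$ is a remainder.

\smallskip
{\sc Step 4: order zero.} Let $p_\rho$ be the leading coefficient of $P_\rho$. Apply Lemma \ref{reduce} to $X_\rho+B_\rho(0)+p_\rho(\theta)$, on $\T^\nu$ and with a single block. Its divisors are those of type (b) in \eqref{div}. We get a small matrix function $q_\rho$ such that $\Id+q_\rho$ conjugates this operator to $X_\rho+\tilde B_\rho$. After this conjugation the full operator still has the form \eqref{step3}, and $P_\rho\in\tilde B_\rho-B_\rho(0)+\Psi^{-1}$.

\smallskip
{\sc Step 5: negative orders.} Suppose that the coefficients of $P_\rho$ of order greater than $r$ are independent of $\theta$, where $r\leq-1$. Let $p_\rho$ now be the coefficient of order $r$. Since $X_\rho$ commutes with $\D$, conjugation by $\Id+q_\rho\D^r$ leaves the higher coefficients unchanged, and replaces $p_\rho$ by
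$$
p_\rho+X_\rho q_\rho+[\tilde B_\rho,q_\rho]\,.
$$
We take $q_\rho$ with zero mean and Fourier coefficients $-T_\iota^\dagger(p_\rho)_\ell$, using the divisors (b). It is small by \eqref{dagger}, and the new coefficient is the mean of $p_\rho$.

After finitely many steps, $P_\rho=\sum_{-M<i\leq0}b_{\rho i}\D^i$ up to a remainder, with small constant matrices $b_{\rho i}$. The product of the transformations of Steps 4 and 5 is $\Id+Q_2$.

\smallskip
{\sc Step 6: the remainder.} The operator is now
$$
\pa_\om+{\cal A}+\bigoplus_\rho\Big((\tilde c_\rho-\ka c_\rho)\pa_y+\sum_ib_{\rho i}\D^i\Big)+R\,.
$$
We move the part $|j|\leq j_0$ of the direct sum into $R$, and conjugate by ${\cal R}$. The result is an operator of the form \eqref{NF}, with low block ${\cal B}_\lo^0(\om)$, plus a remainder. As a block matrix depending on $\psi$, this remainder satisfies $\|R\|_{\sigma+\mu_1}\leq C|R|_{-s_1,s_1}$. Lemma \ref{reduce} on $\T^{\nu-1}$ gives ${\cal D}$ and $Q_3$, with $|Q_3|_{0,\sigma}\leq C\|Q_3\|_\sigma$. This proves 1 and 2.

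\smallskip
{\sc Proof of \eqref{stab}.} The first bound follows from 1. Indeed, for two blocks of the same family, the unbounded corrections appear only through $(\om-\bar\om)\cdot(\ell',j-j')+(\tilde c_\rho-\ka c_\rho)(j-j')$.

For the second, note that every object above is determined, at a given $\ka$, by the value of $z$ at that $\ka$. Moreover the estimates use only upper bounds on derivatives in the parameter. We may therefore freeze $\ka$, and repeat the construction for
$$
z+t\,\frac{z'-z}{\|z'-z\|_{s_0}}\,,\qquad0\leq t\leq\|z'-z\|_{s_0}\,,
$$
with $t$ as the parameter. This family satisfies \eqref{adm}, so 1 gives $|\pa_tT_\iota|\leq C\jap\iota$.
\end{proof}

\subsection{The local inverse}

We now fix
$$
m:=3(p+\nu)+\mu+3\,,\qquad\sigma:=4m+2\,.
$$
This is possible because $p$ and $\mu$ were determined before $\sigma$. Proposition \ref{reduction} then provides $s_0$ and $C$. We may assume $s_0\geq\sigma+m$.

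\begin{proposition}\label{inverse}
Let $\g\leq1/C$, $\e\leq\g^{2C}$, and let $\e$ be small enough. Then the map \eqref{F} satisfies {\rm (F1)-(F3)}, with the sets ${\cal O}(z)$ of Proposition \ref{reduction} and with constants independent of $\e$ and $\g$.
\end{proposition}

\begin{proof}
The expression $\e^{-1}E(\e U,\om)$ is a smooth function of $\e,\ka,\om$ and of the derivatives of $U$ of order at most two. It vanishes for $\e=0$, $z=z_0$. Thus (F1) and (F2) follow from \eqref{equiv} and \eqref{tame}.

Write ${\cal F}'(z)(h,t)=Lh+g\cdot t$, where $t$ collects the variations of $(\om,\lambda)$ and $g$ is a finite list of functions. A bar denotes the value at $\e=0$, $z=z_0$. Thus $\|g-\bar g\|_\sigma\leq C\e^{1/2}$ and $\bar\Phi=V{\cal R}$. We work with complex $(h,t)$, and take real parts at the end. Let
$$
\Theta f:=\Phi^{-1}(0,{\sf a}^{-1}f)\,.
$$
By \eqref{first}, on ${\cal O}(z)$ it is enough to solve
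\begin{equation}\label{Dv}
{\cal D}v+\Theta(g\cdot t)=\Theta f\,,
\end{equation}
and then to apply $(\ka\D)^{-1}$ to the first component of $\Phi v$ to obtain $h$.

Let $Z$ be the finite dimensional space of functions in the low block which do not depend on $\psi$. Let $\Pi_Z$ be the Fourier projection on it, which commutes with ${\cal D}$. Define
$$
{\cal W}(v_0,t):={\cal B}_\lo v_0+\Pi_Z\Theta(g\cdot t)\in Z\,,\qquad v_0\in Z\,.
$$

{\sc Claim:} \emph{$\bar{\cal W}$ is onto for every $\ka\in I$.}

We first show that $\bar g$ spans a complement of the range of $\bar L$ among the functions with harmonics in ${\cal S}$. We use the original angles. Since ${\cal P}$ is Hermitian, the orthogonal complement of this range is spanned by ${\cal N}$, by the functions $v_ie^{\ii\theta_i}$, and by their conjugates. The list $\bar g$ spans the same space as ${\cal N}$ together with the functions
$$
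{\rm Re}\big(\pa_\om{\cal P}\,v_ie^{\ii\theta_i}\big)\,,\qquad{\rm Re}\big(\ii v_ie^{\ii\theta_i}\big)\,.
$$
The components of these two functions along $v_ie^{\ii\theta_i}$ and its conjugate are proportional to $(d_i,d_i)$ and $(\ii,-\ii)$, where $d_i:=v_i^*\pa_\om{\cal P}v_i\in\R$. The adjugate of ${\cal P}(\bar\om_i,\ka k_i)$ is a multiple of $v_iv_i^*$, so $\pa_\om\det{\cal P}$ is a multiple of $d_i$. Since the root is simple, $d_i\neq0$, as required.

Now let $Y\in Z$. The function $\bar\Phi Y$ has only the harmonics $(n_\alpha,j_\alpha)$. Eliminating the second component of $w$, the equation $\bar{\cal L}w+(0,\bar{\sf a}^{-1}\bar g\cdot t)=\bar\Phi Y$ becomes $\bar Lh+\bar g\cdot t=f$, where $f$ has only these harmonics. It is solvable by \eqref{nonres} and the previous paragraph. Applying $\Pi_Z\bar\Phi^{-1}$ proves the claim.

\smallskip
The matrix ${\cal W}$ is bounded in $C^p(I)$, and uniformly $O(\e^{1/2})$-close to $\bar{\cal W}$. It therefore has the right inverse ${\cal W}^*({\cal W}{\cal W}^*)^{-1}$, which is bounded in $C^p(I)$. We define
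$$
(v_0,t):={\cal W}^*({\cal W}{\cal W}^*)^{-1}\Pi_Z\Theta f\,,\qquad v:=v_0+{\cal D}^\dagger(\Id-\Pi_Z)\Theta(f-g\cdot t)\,,
$$
where ${\cal D}^\dagger$ acts on each pair $(\ell',J)\neq(0,\lo)$ by the matrix $T_\iota^\dagger$ of type (d). This solves \eqref{Dv} on ${\cal O}(z)$, and defines $G(z)f:=(h,t)$ for all $\ka$.

The operator $G(z)$ is a finite sum of products of operators of the three kinds in Lemma \ref{local}. Each product contains at most three factors ${\cal C}^{\pm1}$ and at most one factor ${\cal D}^\dagger$. Hence $G(z)$ is local with loss $m$. If $f=\Pi_\La f$, then $\|f\|_{\La,\sigma}=\|f\|_0$. Since $\sigma-m=3m+2$, this gives (F3).
\end{proof}

\section{Measure estimates: proof of Theorem \ref{main}}\label{sec:meas}

Take $\g:=\e^a$ with $a:=\min\{1/(2C),1/(2S)\}$. For small $\e$, Proposition \ref{inverse} and Theorem \ref{NM} provide $z_n$ and $z_\infty$. Let
$$
{\cal O}_\infty:=\bigcap_{0\leq n\leq\infty}{\cal O}(z_n)\,.
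$$
For $\ka\in{\cal O}_\infty$ we have ${\cal F}(z_\infty)=0$, and the counterterms vanish by Lemma \ref{noether}. Hence $\e U_\infty$ gives a smooth solution of \eqref{EL}. Its frequency is Diophantine, by \eqref{mel} for the divisors (a). By \eqref{conv}, it satisfies \eqref{close} with amplitude $\e\xi$.

\begin{lemma}\label{measure}
For $\e$ small enough, uniformly in $\xi\in\Xi$, we have ${\rm meas}(I\setminus{\cal O}_\infty)\leq\g^{1/(2p)}$.
\end{lemma}

\begin{proof}
Fix $\iota$. By \eqref{conv} and \eqref{stab},
$$
|\det T_\iota(z_n)-\det T_\iota(z_\infty)|\leq C\jap\iota^C2^{-n}\,.
$$
This is at most $\g\jap\iota^{-\tau}$ for $n\geq n_\iota:=C'\log(\jap\iota/\g)$. Therefore, if \eqref{mel} fails for the index $\iota$ at some $z_n$, then $|\det T_\iota(z_n)|<3\g\jap\iota^{-\tau}$ for some $n<n_\iota$ or for $n=\infty$. By \eqref{stab}, Lemma \ref{trans} applies to each of these sets. Thus
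$$
{\rm meas}(I\setminus{\cal O}_\infty)\leq C\sum_\iota\log(\jap\iota/\g)\,\g^{1/p}\jap\iota^{-\nu-3}\leq C\g^{1/p}\log(1/\g)\,.\qedhere
$$
\end{proof}

\noindent
{\sc Proof of Theorem \ref{main} completed.} Let ${\cal G}$ be the set of pairs $(\ka,\xi)\in{\cal I}\times\R_+^\nu$ for which a solution as in the theorem exists, and let ${\cal C}_\ka$ be its sections. The set ${\cal G}$ is the projection of a Borel subset of a Polish space, so it is Lebesgue measurable.

For an integer $q$ let $\Xi_q:=\{1/2\leq|\xi|\leq1,\ \min_i\xi_i\geq1/q\}$, and let
$$
b_n(\ka):={\rm meas}\{\xi\in\Xi_q:\ 2^{-n}\xi\notin{\cal C}_\ka\}\,.
$$
By Lemma \ref{measure} with $\e=2^{-n}$, and Fubini's theorem, $\int_Ib_n\,d\ka$ decays geometrically in $n$. Hence $b_n(\ka)\to0$ for almost every $\ka\in I$, simultaneously for all $q$. The sets $\Xi_q$ exhaust the shell $\{1/2\leq|\xi|\leq1\}\cap\R_+^\nu$, so ${\cal C}_\ka$ has density one at the origin. Countably many intervals $I$ cover almost all of ${\cal I}$, and the theorem follows. \qed

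\begin{remark}\label{red}
The solution depends on $x$ only through $y=\om_\nu t+\ka x$, and $\Phi$ is a family of operators on functions of $y$, parametrized by $\psi$. Proposition \ref{reduction} at $z=z_\infty$ thus shows that $\Phi(\om't)$ transforms the linearized equation, for perturbations with the minimal spatial period of the solution, into the constant coefficient systems $\dot v_J+{\cal B}_Jv_J=0$, of bounded dimension.
\end{remark}

\begin{remark}\label{mass}
The proof is unchanged if the terms of $\Lag$ of order at least three depend smoothly on $\ka$, with {\rm (H1)} and {\rm (H2)} holding locally uniformly. After a dilation of $(t,x)$, Corollary \ref{KG} therefore holds also on the circle of length $2\pi$, with a fixed $F$ and masses $tm_1,\dots,tm_N$, for almost every $t>0$.
\end{remark}

\section{Applications}\label{sec:app}

\subsection{Klein-Gordon systems}

\begin{lemma}\label{KGlem}
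Consider \eqref{LKG} with $c_a>0$ and $m_a\in\R$. Let $(a_i,k_i)$ be modes with $k_i\neq0$, such that the numbers $r_i:=m_{a_i}/(c_{a_i}k_i)^2$ are distinct and nonzero. Assume that
\begin{equation}\label{squares}
b\neq a_i\,,\quad c_b=c_{a_i}\qquad\Longrightarrow\qquad m_b/m_{a_i}\notin\{1,4,9,\dots\}\,.
\end{equation}
Then, on the half-line where all $\ka^2+r_i>0$, the functions $\bar\om_i=c_{a_i}|k_i|\sqrt{\ka^2+r_i}$ satisfy {\rm (N1)} and {\rm (N2)}. They are simple roots for all but finitely many $\ka$.
\end{lemma}

\begin{proof}
The constant $1$ and the functions $\sqrt{\ka^2+r}$, for distinct real $r$, are linearly independent, because as functions of $\ka^2$ the latter have distinct branch points. The function $\ka$ is the case $r=0$. This proves (N1).

Suppose that $(\bar\om\cdot\ell)^2\equiv c_b^2\ka^2(k\cdot\ell)^2+m_b$ with $\ell\neq0$. By the same independence, $\ell=qe_i$ for some $i$ and $q$. Comparing coefficients, $c_b=c_{a_i}$ and $m_b=q^2m_{a_i}$. By \eqref{squares}, $b=a_i$ and $q=\pm1$. This proves (N2) and the last statement.
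\end{proof}

If the speeds are distinct and the masses are positive, then (H1), (H2) and \eqref{squares} hold automatically. This proves Corollary \ref{KG}.

\subsection{The Euler-Maxwell system}

An electron fluid on a uniform ion background satisfies
\begin{gather*}
n_t+{\rm div}(n{\bf v})=0\,,\qquad{\bf v}_t+{\bf v}\cdot\nabla{\bf v}+\nabla W'(n)=-{\bf E}-{\bf v}\times{\bf B}\,,\\
{\bf E}_t-c^2{\rm curl}\,{\bf B}=n{\bf v}\,,\qquad{\bf B}_t+{\rm curl}\,{\bf E}=0\,,\qquad{\rm div}\,{\bf E}=1-n\,,\qquad{\rm div}\,{\bf B}=0\,.
\end{gather*}
We assume that the internal energy $W$ is smooth, and that $0<c_s^2:=W''(1)<c^2$. Given two functions $E(t,x)$ and $A(t,x)$, set
$$
n=1-E_x\,,\qquad{\bf v}=(E_t/n,A,0)\,,\qquad{\bf E}=(E,-A_t,0)\,,\qquad{\bf B}=(0,0,A_x)\,.
$$
The system reduces to
$$
\pa_tv_1+\pa_x\big(\tfrac12v_1^2+W'(n)+\tfrac12A^2\big)+E=0\,,\qquad A_{tt}-c^2A_{xx}+nA=0\,.
$$
These are the Euler-Lagrange equations of
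$$
\Lag=\frac{E_t^2}{2(1-E_x)}-W(1-E_x)-\frac{E^2}2+\frac12\big(A_t^2-c^2A_x^2-(1-E_x)A^2\big)\,.
$$
Up to a constant and a multiple of $E_x$, this is \eqref{LKG} with speeds $c_s$, $c$ and masses $1$. Corollary \ref{KG} gives:

\begin{corollary}
Choose finitely many plasma waves and light waves, with nonzero integer sites $k_i$ and $k_j'$, such that the numbers $c_s|k_i|$ and $c|k'_j|$ are all distinct. For almost every spatial period, and for amplitudes in a set of density one at the origin, their linear superposition continues to a global, smooth, quasi-periodic solution of the Euler-Maxwell system.
\end{corollary}

\subsection{Sigma models and wave maps}

Let $g$ be a Riemannian metric on $\R^N$ and $B$ a two-form, and consider
$$
\Lag=\tfrac12g_u(u_t,u_t)-\tfrac12g_u(u_x,u_x)+B_u(u_t,u_x)-V(u)\,.
$$
Here ${\sf a}=-{\sf c}=g$ and ${\sf b}=0$, so (H1) holds, with two characteristics of multiplicity $N$. At a nondegenerate minimum of $V$, in suitable linear coordinates, $\Lag$ has the form \eqref{LKG} up to a null Lagrangian. All the speeds equal $1$, and the masses are the eigenvalues of the Hessian of $V$ with respect to $g$. Theorem \ref{main} thus applies to all the modes allowed by Lemma \ref{KGlem}.

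The potential is not always needed.

\begin{corollary}
Let $\Sigma$ be a surface of revolution with metric $dr^2+f(r)^2d\phi^2$, where $f(0)=1$, $f'(0)=0$ and $f''(0)\neq0$. For every $\nu$ there are smooth quasi-periodic wave maps $\R\times\T\to\Sigma$, with image arbitrarily close to the geodesic $r=0$, whose component $r$ has $\nu$ rationally independent frequencies.
\end{corollary}

\begin{proof}
Write $\phi=t+\varphi$. Then
$$
\Lag=\tfrac12(r_t^2-r_x^2)+\tfrac12f(r)^2\big((1+\varphi_t)^2-\varphi_x^2\big)\,.
$$
Up to $\frac12+\varphi_t$, this is \eqref{LKG} with speeds $1,1$ and masses $-f''(0),0$. Hypothesis (H1) holds as above, and (H2) holds because $\Lag$ does not depend on $\varphi$. Apply Lemma \ref{KGlem} and Theorem \ref{main} to the sites $1,\dots,\nu$ of the field $r$. The wave map equation is invariant under dilations of $(t,x)$, so the spatial period can be rescaled to $2\pi$.
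\end{proof}

\section{Appendix}

{\sc Proof of Lemmata \ref{straight} and \ref{reduce}.} Both follow from a Newton iteration with truncations $K_n:=K_0^{(3/2)^n}$, $K_0:=\g^{-1}$.

\smallskip
{\it The step for Lemma \ref{straight}.} Given $\pa_\om+(c_n+r_n)\pa_y$, define
$$
\beta_n:=-\sum_{0<|\ell|\leq K_n}\big(\ii(\om\cdot\ell+c_n\ell_\nu)\big)^\dagger(r_n)_\ell\,e^{\ii\ell\cdot\theta}\,,
$$
$$
c_{n+1}:=c_n+(r_n)_0\,,\qquad r_{n+1}:=\big(\Pi_{K_n}^\perp r_n+r_n\pa_y\beta_n\big)\circ g_{\beta_n}^{-1}\,.
$$
These are real. Where all the cut-offs used equal one, ${\cal C}_{\beta_n}$ conjugates the $n$-th operator to the next. We put $a_n:=[r_n]_s$ and $b_n:=[r_n]_{s+\mu_1}$, with $s\geq s_*$.

\smallskip
{\it The step for Lemma \ref{reduce}.} Given ${\cal D}_n+R_n$, let $[R_n]$ be the part of $R_n$ with indices $(0,J,J)$. For the other indices set $(W_n)_\iota:=-T_\iota^\dagger(R_n)_\iota$ if $\jap\iota\leq K_n$, using the divisors of ${\cal D}_n$, and collect the terms with $\jap\iota>K_n$ in $R_n^>$. Define
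$$
{\cal D}_{n+1}:={\cal D}_n+[R_n]\,,\qquad R_{n+1}:=(\Id+W_n)^{-1}\big(R_n^>+R_nW_n-W_n[R_n]\big)\,.
$$
Where all the cut-offs used equal one, $\Id+W_n$ conjugates the $n$-th operator to the next. The weight is subadditive under matrix products, so
$$
\|RW\|_s\leq C_s(\|R\|_s\|W\|_0+\|R\|_0\|W\|_s)\,,\qquad\|W^i\|_s\leq i^{s+1}\|W\|_s\|W\|_0^{i-1}\,.
$$
We put $a_n:=\|R_n\|_s$ and $b_n:=\|R_n\|_{s+\mu_1}$.

\smallskip
{\it Convergence.} We use \eqref{dagger}, together with \eqref{tame} in the first case and the last inequalities in the second. The factors $\g^{-1}\leq K_n$, and for small $\g$ the constants depending on $s$, can be absorbed in powers of $K_n$. We obtain an exponent $\mu_0$, independent of $s$ and $\mu_1$, such that the following holds as long as $K_n^{\mu_0}a_n\leq1$. The function $\beta_n$, or the matrix $W_n$, has $s$-norm at most $K_n^{\mu_0-1}a_n$, and
$$
a_{n+1}\leq K_n^{\mu_0}a_n^2+K_n^{\mu_0-\mu_1}b_n\,,\qquad b_{n+1}\leq K_n^{\mu_0}b_n\,.
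$$
Take $\mu_1:=6\mu_0+4$, and suppose that $a_0\leq b_0=\eta\leq\g^{\mu_1}$. By induction,
$$
a_n\leq\eta\,(K_0/K_n)^{2\mu_0+2}\,,\qquad b_n\leq\eta\,(K_n/K_0)^{2\mu_0}\,.
$$
In particular $\sum_nK_n^{\mu_0}a_n\leq2\eta\g^{-\mu_0}$. Hence the normal forms converge. So do the maps $g_{\beta_n}\circ\dots\circ g_{\beta_0}$ and the products $(\Id+W_0)\cdots(\Id+W_n)$, in the $s$-norm, with the stated bounds. The construction does not depend on $s$. Since $s$ is arbitrary, $\beta$ is small in Lemma \ref{straight}.

Finally, for the indices used at step $n$, the determinant of the divisor differs from its final value by at most $CK_n^Ca_n$, with an exponent depending only on the dimension. This is at most $\g\jap\iota^{-\tau}$ if $\mu_0$ was chosen large enough. So \eqref{mel} for the final divisors implies that all the cut-offs equal one. The conjugation identities then hold at every step, and pass to the limit. \qed

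\end{document}
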